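# The K-theoretic blowup equations for every simple gauge group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakajima and Yoshioka proved that the characters of the rings of functions on the moduli spaces of $SU(r)$-instantons satisfy blowup equations. We prove these equations for every simple group, including the exceptional ones, and for every topological type on the exceptional curve. This proves a conjecture of Keller and Song and determines the Hilbert series of all instanton moduli spaces on $\mathbb R^4$. The main new step is an equivariant local product theorem for singular moduli spaces, which replaces the Young diagram calculus of type A.

## 1. Results

### Notation

Let $\mathfrak g$ be a simple complex Lie algebra, with adjoint group $G$, maximal torus $T$, roots $\Delta$ and dual Coxeter number $h$. Let $\Lambda\supset\Lambda_0$ be the coweight and coroot lattices. Identify $\mathfrak t$ with $\mathfrak t^*$ by the invariant form for which long roots have square length $2$. Then
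$$\sum_{\alpha\in\Delta}(\alpha,\lambda)\,\alpha=2h\lambda. \tag{1}$$

Let $\mathrm{Bun}^n$ be the moduli space of $G$-bundles on $\mathbb P^2$ of instanton number $n$, trivialized on the line $\ell=\{z_0=0\}$. The torus $\mathbb T=(\mathbb C^*)^2\times T$ acts on it. We normalize the action so that the function $x_i=z_i/z_0$ has character $t_i$, and the root space $\mathfrak g_\alpha$ of the framing has character $a^\alpha$. Put
$$Z_n(t_1,t_2,a)=\operatorname{ch}H^0(\mathrm{Bun}^n,\mathcal O),\qquad Z(t_1,t_2,a;q)=\sum_{n\ge0}Z_nq^n .$$
The series $Z_n$ is a rational function by Proposition 7. It is the character of the coordinate ring of the normalized Uhlenbeck space. Normality of the Uhlenbeck space of [BFG] is not assumed.

For $\lambda\in\Lambda$ put
$$L_\lambda=\prod_{(\alpha,\lambda)>0}\ \prod_{\substack{i,j\ge0\\ i+j\le(\alpha,\lambda)-1}}(1-a^{-\alpha}t_1^{-i}t_2^{-j})\prod_{\substack{i,j\ge0\\ i+j\le(\alpha,\lambda)-2}}(1-a^{\alpha}t_1^{i+1}t_2^{j+1}).$$

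Each class $\kappa\in\Lambda/\Lambda_0$ contains a unique dominant $\omega$ with $(\alpha,\omega)\in\{0,\pm1\}$ for all roots $\alpha$. Put $\delta=(\omega,\omega)/2$. Let $\Xi_{\kappa,n}$ be the finite set of triples $\xi=(\lambda,n_1,n_2)\in\kappa\times\mathbb Z_{\ge0}^2$ with
$$\tfrac12(\lambda,\lambda)+n_1+n_2=n+\delta .$$
Define
$$w_\xi=a^\lambda(t_1t_2)^{(\lambda,\lambda)/2}t_1^{n_1}t_2^{n_2},\qquad
Z_\xi=\frac{Z_{n_1}(t_1,t_2/t_1,at_1^\lambda)\,Z_{n_2}(t_1/t_2,t_2,at_2^\lambda)}{L_\lambda},$$
$$\widehat Z_{\kappa,d,n}=\sum_{\xi\in\Xi_{\kappa,n}}w_\xi^{-d}Z_\xi .$$
Here $(at^\lambda)^\alpha=a^\alpha t^{(\alpha,\lambda)}$, and $w_\xi$ is a character of a finite cover of $\mathbb T$.

### Statements

**Theorem 1.** *For every simple $\mathfrak g$ and every $n\ge0$,*
$$\widehat Z_{0,d,n}=Z_n\qquad(0\le d\le h),$$
*and for $\kappa\ne0$,*
$$\widehat Z_{\kappa,d,n}=\begin{cases}Z_n,&d=0,\\ 0,&0<d<h,\\ (-1)^{2h\delta}(t_1t_2)^{-h\delta}Z_n,&d=h.\end{cases}$$

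For $\mathfrak g=\mathfrak{sl}_r$ this is the main theorem of [NY2]. The dictionary is $t_i=e^{-\beta\varepsilon_i}$, $a^\alpha=e^{-\beta\langle\vec a,\alpha\rangle}$ and $q=\mathfrak q\beta^{2r}(t_1t_2)^{r/2}$. Their correlation function is then $\sum_n\widehat Z_{\kappa,d,n}q^{n+\delta}$.

**Corollary 2.** *The $Z_n$ are determined by $Z_0=1$ and*
$$Z_n=\sum_{\substack{\xi\in\Xi_{0,n}\\ n_1,n_2<n}}\frac{(1-t_1^n/w_\xi)(1-t_2^n/w_\xi)}{(1-t_1^n)(1-t_2^n)}\,Z_\xi\qquad(n\ge1).$$

**Corollary 3.** *Each $q$-coefficient of $(1-t_1)(1-t_2)\log Z$ is regular at every point $(1,1,a)$ such that $a^\alpha\neq1$ for all roots $\alpha$.*

For the cohomological limit, put $t_i=e^{-\beta\varepsilon_i}$, $a=e^{-\beta\mathbf a}$ and $w_\xi=e^{-\beta\mu_\xi}$. For $\xi\in\Xi_{0,n}$, let $z_n$ and $z_\xi$ be the limits of $\beta^{2hn}Z_n$ and $\beta^{2hn}Z_\xi$ as $\beta\to0$. Thus $z_n$ is the equivariant volume of the Uhlenbeck space.

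**Corollary 4.** *The sum $\sum_{\xi\in\Xi_{0,n}}\mu_\xi^{\,j}z_\xi$ equals $z_n$ for $j=0$ and vanishes for $0<j<2h$.*

### Previous work and what is new

The theorem of [NY2] has been extended within type A, for example to Chern–Simons terms [GNY, NY3] and to adjoint matter [KLT]. These proofs use the smooth moduli spaces of framed torsion-free sheaves. Outside type A, the Uhlenbeck space has no symplectic resolution [N].

For general groups, the cohomological equations are discussed in [NY1, §9], subject to assumptions on the Uhlenbeck spaces of the blowup. In simply-laced type, the cohomological theory also has a $\mathcal W$-algebra counterpart [BFN, ACF].

Keller and Song [KS] conjectured the K-theoretic equations with $\kappa=0$ and the recursion of Corollary 2, and tested them for one and two instantons. A physical derivation, with the range $0\le d\le h$, appears in [KKLLS].

To my knowledge, Theorem 1 had not been proved in any of the types B, C, D, E, F, G, apart from low-rank coincidences with type A. We treat pure gauge theory only.

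The strategy of combining localization with Kawamata–Viehweg vanishing comes from [NY2]. The deductions of the corollaries follow [NY1, NY2]. Degenerating $G$-bundles to torsion-free sheaves with a bracket is an idea of Gómez and Sols [GS]. The new steps are these:

* a proof of the product structure near fixed points, anticipated in [NY1, §9], in a form that survives resolution of singularities (§4);
* a $2h$-th root of the adjoint determinant bundle on the resolved moduli space (§5);
* a duality argument that avoids computing the discrepancies of the resolution (§6).

## 2. Results used

Let $p:\widehat{\mathbb P}^2\to\mathbb P^2$ be the blowup of $0\in\mathbb A^2$, with exceptional curve $C$. The letter $X$ denotes either surface.

**(A) Framed sheaves** [NY1, NYL]. Consider torsion-free sheaves $F$ on $X$ with $c_1=0$ and $c_2=c$, locally free along $\ell$, with a framing $F|_\ell\cong\mathfrak g\otimes\mathcal O_\ell$. They have a smooth quasi-projective fine moduli space $M(X,c)$, with universal sheaf $\mathcal F$. There is a projective equivariant morphism
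$$\varpi:M(X,c)\to M_0(c),\qquad F\mapsto\Big((p_*F)^{\vee\vee},\ [(p_*F)^{\vee\vee}/p_*F]+[R^1p_*F]\Big),$$
where $p=\mathrm{id}$ if $X=\mathbb P^2$, and brackets denote $0$-cycles on $\mathbb A^2$.

The Uhlenbeck space $M_0(c)$ is affine, and the diagonal $\mathbb C^*\subset(\mathbb C^*)^2$ contracts it to a point. Adding $k[0]$ is a closed embedding $M_0(c)\to M_0(c+k)$. For $X=\mathbb P^2$, the map $\varpi$ is an isomorphism over the locus of vector bundles. The trace form and Serre duality define a symplectic form of character $t_1t_2$ on $M(\mathbb P^2,c)$.

**(B) Nefness** [NY2, Proposition 3.7]. The line bundle
$$\mathcal D=\det R\Gamma(\mathcal F\otimes\mathcal O_C(C))$$
on $M(\widehat{\mathbb P}^2,c)$ is $\varpi$-nef. Its class is the divisor $-\mu(C)$ of [NY2], by Riemann–Roch.

**(C) $G$-bundles** [BFG]. A framed $G$-bundle on $\mathbb P^2$ lifts to the simply connected cover of $G$. Its adjoint bundle has $c_2=2hn$, where $n\in\mathbb Z_{\ge0}$ is the instanton number. Each $\mathrm{Bun}^n$ is nonempty and irreducible.

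**(D) Functorial resolution** [Te]. Reduced noetherian quasi-excellent $\mathbb Q$-schemes have projective resolutions that are isomorphisms over the regular locus and commute with pullback by regular morphisms. In particular, algebraic group actions lift. The theorem applies to the completion $R\to\widehat R$ of a reduced finitely generated $\mathbb C$-algebra along an ideal, since this map is regular and $\widehat R$ is excellent [V].

**(E) Symplectic singularities.** If the singular locus of a normal variety has codimension at least $4$, then $2$-forms on its smooth locus extend to any resolution [F]. If a symplectic form on the smooth locus of a normal variety extends to a resolution, the variety has rational Gorenstein singularities [B].

**(F) Vanishing.** Let $\pi:Y\to U$ be a projective surjection of irreducible quasi-projective varieties, with $Y$ smooth.

1. If $\mathcal L$ is $\pi$-nef and $\pi$-big, then $R^i\pi_*(K_Y\otimes\mathcal L)=0$ for $i>0$ [KMM, Theorem 1-2-3].
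2. If $U$ has rational singularities, and the general fibre is connected with $H^{>0}(\mathcal O)=0$, then $R\pi_*\mathcal O_Y=\mathcal O_U$ [Ko, Theorem 7.1]. This is stated there for projective varieties. One reduces to that case by passing to a birationally equivalent morphism of smooth projective varieties.

**(G) Localization** [Th]. On a $\mathbb T$-variety with proper fixed locus, equivariant coherent sheaves have an Euler characteristic $\chi\in\operatorname{Frac}R(\mathbb T)$. It commutes with proper pushforward and is multiplicative on products. On an affine variety contracted to a point by a one-parameter subgroup, it is the rational function whose expansion is the character of $H^0$.

If $Y$ is smooth, $\mathcal V$ is a vector bundle, and $S$ runs over the fixed components, then
$$\chi(Y,\mathcal V)=\sum_S\chi\big(S,\ \mathcal V|_S/\textstyle\bigwedge_{-1}N_S^*\big).$$
Serre duality on each $S$ gives
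$$\chi(Y,K_Y)=(-1)^{\dim Y}\,\overline{\chi(Y,\mathcal O_Y)}, \tag{2}$$
where the bar inverts all characters.

## 3. Degenerations of framed $G$-bundles

Let $E$ be a vector bundle on the complement of a finite subset of $X\setminus\ell$, trivial on $\ell$. It is then trivial on a general line. Hence
$$H^0(E(-k\ell+jC))=0\qquad(k\ge1,\ j\in\mathbb Z), \tag{3}$$
where $C$ is omitted if $X=\mathbb P^2$. By Serre duality, every framed sheaf $F$ satisfies
$$H^2(X,F(-k\ell+jC))=0\qquad(k\le2,\ j\in\mathbb Z). \tag{4}$$

By (3), a section of any tensor bundle of $E$ is determined by its restriction to $\ell$. This remains true in families over any finite type base, by induction on length for Artinian bases and then Krull's intersection theorem. We call this property *rigidity*.

A *Lie bundle* is a vector bundle with a Lie bracket whose fibres are isomorphic to $\mathfrak g$. Since $H^2(\mathfrak g,\mathfrak g)=0$, it is étale locally constant. Since $X$ is simply connected, framed Lie bundles on $X$ are the same as framed $G$-bundles, also in families. The same holds on $\mathbb P^1$ with a framing at one point.

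**Lemma 5.** *There is a closed invariant subscheme $\mathcal Y(X,c)\subset M(X,c)$ representing the families for which the bracket on $\ell$ extends to a Lie bundle structure on the locally free locus. The extension is unique. It suffices that it exist on an open subset of that locus which contains $\ell$ and has fibrewise finite complement in $X$.*

*Proof.* Let $b_2$ be the Killing form of $\mathfrak g$, and let $b_3(x,y,z)=b_2([x,y],z)$. By [EGA, 7.7.8], the functor
$$S\mapsto\operatorname{Hom}(\mathcal F_S^{\otimes k},\mathcal O_{X\times S})$$
is represented by $\operatorname{Spec}\operatorname{Sym}\mathcal N_k$ for a coherent sheaf $\mathcal N_k$ on $M(X,c)$. Restriction to $\ell$ corresponds to a map $\mathfrak g^{\otimes k}\otimes\mathcal O\to\mathcal N_k$. This map is surjective by (3) and Nakayama's lemma. Therefore the condition that $b_2$ and $b_3$ extend defines a closed subscheme $\mathcal Y(X,c)$.

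Suppose they extend. For each sheaf in the family, $\det b_2$ is a function on the complement of a finite subset of $X$, so it is a nonzero constant. Thus $b_2$ and $b_3$ define a bracket on the locally free locus. By rigidity it is a Lie bracket with Killing form $b_2$. Its fibres are semisimple, hence isomorphic to $\mathfrak g$ by connectedness.

Conversely, a Lie bundle structure on an open subset as in the statement extends $b_2$ and $b_3$ to that subset. They then extend everywhere by Hartogs' theorem for $\mathcal O_{X\times S}$. Uniqueness follows from rigidity. ∎

Let $B(X,c)\subset\mathcal Y(X,c)$ be the open locus of vector bundles. It is the moduli space of framed $G$-bundles, with tangent spaces $H^1(E(-\ell))$. By (3), (4) and Riemann–Roch, it is smooth of pure dimension $c$. Let $Y(X,c)$ be its closure, with the reduced structure. For every $F\in\mathcal Y(X,c)$, the bracket extends to $F^{\vee\vee}$ and makes it a framed Lie bundle.

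**Lemma 6.** *Let $S$ be a smooth irreducible variety, and let $E$ be a Lie bundle on $\mathbb P^1\times S$ trivialized on $\infty\times S$. Put $\mathcal D_E=\det R\Gamma(E(-1))$. Let $\theta$ be the canonical section of $\mathcal D_E^{-1}$, which vanishes exactly where $E$ is nontrivial.*

*(a) There are $k\ge1$ and a line bundle $\mathcal L$ with $\mathcal L^{2hk}\cong\mathcal D_E^{\,k}$.*

*(b) If $\theta\not\equiv0$, all coefficients of $\operatorname{div}\theta$ are divisible by $2h$.*

*Proof.* (a) Map a closed connected oriented real surface $\Sigma$ to $S$. By Grothendieck–Riemann–Roch,
$$\langle c_1(\mathcal D_E),\Sigma\rangle=-\langle c_2(E),S^2\times\Sigma\rangle .$$
The $G$-bundle on $S^2\times\Sigma$ is given by a clutching map $g:S^1\times\Sigma\to G$ with $g(1,\cdot)=1$. Its Chern number is $\pm\int g^*y$, where $y$ is the pullback of a generator of $H^3(SL(\mathfrak g),\mathbb Z)$.

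Since $y$ is primitive, replacing $g(z,s)$ by $g(z,s)g(z,s_0)^{-1}$ does not change the integral. The new map is trivial on $\pi_1$, so it lifts to the simply connected cover of $G$. There $y$ is $2h$ times a generator, because the adjoint representation has Dynkin index $2h$.

Hence $c_1(\mathcal D_E)$ is divisible by $2h$ modulo torsion. For some $k\geq1$, the class $c_1(\mathcal D_E^{\,k})$ therefore vanishes in $H^2(S,\mathbb Z/2hk)$. The Kummer sequence gives $\mathcal L$.

(b) Restricting to a transversal curve, we may assume that $S$ is a smooth curve and that $\theta$ has a single zero $s$. Over $S\setminus s$, the trivialization at $\infty$ extends to all of $\mathbb P^1$. Use it to extend $E$ trivially over the missing points of the smooth completion of $S$. Then $\operatorname{ord}_s\theta=-\deg\mathcal D_E$, which is divisible by $2h$ by (a). ∎

Fix a nonzero linear form $u$ in $z_1,z_2$. By (3) and (4), the spaces $H^1(F(-2\ell))$ and $H^1(F(-\ell))$ form vector bundles of rank $c$ on $M(X,c)$. Both $z_0$ and $u$ map the first to the second, and $z_0$ is an isomorphism. Define the monic polynomial
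$$J_F(x)=\det(x-z_0^{-1}u).$$
It is the canonical section $\theta$ for the restriction of $F(-\ell)$ to the curve $u=xz_0$. Lemma 6(b), applied to this pencil, gives:
$$J_E\ \text{is the $2h$-th power of a monic polynomial for every } E\in\mathrm{Bun}^n. \tag{5}$$
Being such a power is a closed condition, and the coefficients of the root are polynomials in those of the power.

Put $Y_n=Y(\mathbb P^2,2hn)$, and let $U_n$ be the normalization of the affine variety $\varpi(Y_n)$. The following facts are presumably known to experts.

**Proposition 7.** *We have $\mathbb C[U_n]=H^0(\mathrm{Bun}^n,\mathcal O)$. The variety $U_n$ has rational Gorenstein singularities, and $K_{U_n}\cong(t_1t_2)^{hn}\mathcal O$. Consequently*
$$\overline{Z_n}=(t_1t_2)^{hn}Z_n. \tag{6}$$

*Proof.* Let $F\in Y_n$, and let $m_y$ be the length of $F^{\vee\vee}/F$ at $y\in\mathbb A^2$. Then
$$J_F(x)=J_{F^{\vee\vee}}(x)\prod_y(x-u(y))^{m_y}.$$
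Both $J_F$ and $J_{F^{\vee\vee}}$ are $2h$-th powers by (5). Choosing $u$ to separate the singular points shows that $2h$ divides each $m_y$. Thus, as sets,
$$\varpi(Y_n)\subset\bigsqcup_{k=0}^n\mathrm{Bun}^{n-k}\times 2h\cdot\operatorname{Sym}^k\mathbb A^2 . \tag{7}$$
So $U_n\setminus\mathrm{Bun}^n$ has codimension at least $2h-2\ge2$. This proves the first claim.

For a Lie bundle $E$, the subbundle $\operatorname{ad}E\subset\mathcal End\,E$ is an orthogonal direct summand for the trace form. Hence the symplectic form in (A) restricts to a symplectic form on $\mathrm{Bun}^n$. Its top power trivializes $K_{U_n}$, with character $(t_1t_2)^{hn}$.

If $h\ge3$, the codimension above is at least $4$, and (E) applies. If $h=2$, then $\mathfrak g=\mathfrak{sl}_2$ and $U_n$ is the normalized rank two Uhlenbeck space. It has a symplectic resolution by framed rank two sheaves, so (E) applies again. Finally, (6) is (2) on an equivariant resolution of $U_n$. ∎

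## 4. The local product theorem

For $\lambda\in\Lambda$, consider the equivariant framed Lie bundle
$$E_\lambda=\mathfrak t\otimes\mathcal O\ \oplus\ \bigoplus_\alpha\mathfrak g_\alpha\otimes\mathcal O(-(\alpha,\lambda)C)$$
on $\widehat{\mathbb P}^2$. By (1), it has $c_2=h(\lambda,\lambda)$. Put $W_\lambda=H^1(E_\lambda(-\ell))$.

Let $\mathfrak m=(x_1,x_2)$. For $k\ge0$,
$$H^1(\mathcal O(-kC-\ell))=\mathbb C[x_1,x_2]/\mathfrak m^k,\qquad H^1(\mathcal O(kC-\ell))=H^0(R^1p_*\mathcal O(kC)).$$
The second space has basis $x_1^{-i-1}x_2^{-j-1}$, where $i,j\ge0$ and $i+j\le k-2$. Pairing $\alpha$ with $-\alpha$ and using (1), we obtain
$$\textstyle\bigwedge_{-1}W_\lambda^*=L_\lambda,\qquad\det W_\lambda=a^{h\lambda},\qquad W_\lambda^{\mathbb T}=0. \tag{8}$$

Consider the charts
$$V_1=\operatorname{Spec}\mathbb C[x_1,x_2/x_1],\qquad V_2=\operatorname{Spec}\mathbb C[x_1/x_2,x_2],$$
with origins $o_1,o_2$. Let $X_i\cong\mathbb P^2$ be the projective completion of $V_i$. The sections $x_i^{(\alpha,\lambda)}e_\alpha$, with $e_\alpha\in\mathfrak g_\alpha$, identify $E_\lambda|_{V_i}$ with the trivial Lie bundle. This identification is equivariant if $\mathbb T$ acts on $X_1$, $X_2$ and their framings through the automorphisms
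$$(t_1,t_2,a)\mapsto(t_1,t_2/t_1,at_1^\lambda),\qquad (t_1,t_2,a)\mapsto(t_1/t_2,t_2,at_2^\lambda). \tag{9}$$
We use these actions from now on.

Fix $m_1,m_2\ge0$, and put $c=h(\lambda,\lambda)+m_1+m_2$. Let $Q_i$ be the reduced Quot scheme of subsheaves of $\mathfrak g\otimes\mathcal O_{X_i}$ whose quotient has length $m_i$ and is supported at $o_i$. Then $Q=Q_1\times Q_2$ also parametrizes subsheaves of $E_\lambda$. The maps
$$Q_i\to\mathcal Y(X_i,m_i),\qquad Q\to\mathcal Y(\widehat{\mathbb P}^2,c)$$
are proper, and they are monomorphisms by rigidity. Hence they are closed embeddings.

**Theorem 8.** *The formal completions of*
$$Y(\widehat{\mathbb P}^2,c)\qquad\text{and}\qquad W_\lambda\times Y(X_1,m_1)\times Y(X_2,m_2)$$
*along their intersections with $Q$ and $0\times Q_1\times Q_2$ are $\mathbb T$-equivariantly isomorphic. The same holds for their functorial resolutions, completed along the preimages of these subsets.*

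*Proof.* Steps 1–3 prove the first statement with $\mathcal Y$ in place of $Y$. For this it suffices to give a bijection on $A$-points, natural in $A$ and commuting with $\mathbb T$, for finitely generated $\mathbb C$-algebras $A$. Let $I$ be the nilradical of $A$.

We use the following inverse function principle. For arbitrary vector spaces $V,V'$, linear maps $\psi_r:V^{\otimes r}\to V'$, $r\ge1$, define a *power series*
$$V\otimes I\to V'\otimes I,\qquad v\mapsto\sum_r\psi_r(v,\dots,v).$$
If $\psi_1$ is an isomorphism, this map is bijective, as one sees by solving successively modulo $I^2,I^3,\dots$. The maps to which we apply this are power series by the Campbell–Hausdorff formula.

*Step 1: deformations on the punctured surfaces.* Put $X^\circ=\widehat{\mathbb P}^2\setminus\{o_1,o_2\}$ and $\mathcal G=E_\lambda(-\ell)$. A *deformation* is a framed Lie bundle on $X^\circ\times\operatorname{Spec}A$, identified modulo $I$ with $E_\lambda$.

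Deformations are trivial on affine open sets, since $\operatorname{Aut}\mathfrak g$ is smooth and infinitesimal automorphisms on $\ell$ lift to such sets. All derivations of $\mathfrak g$ are inner, so deformations are classified by $H^1(X^\circ,\exp(\mathcal G\otimes I))$.

Cover $X^\circ$ by the invariant affine open sets
$$O_0=V_1\cap V_2,\qquad O_1=\{z_1\ne0\},\qquad O_2=\{z_2\ne0\}.$$
The intersections $O_{01}$, $O_{02}$ and $O_{012}$ all equal the open torus. A cocycle is therefore an *arbitrary* pair $(g_{01},g_{12})$, with $g_{02}=g_{01}g_{12}$. Taking logarithms identifies cocycles with $\mathsf Z\otimes I$, where
$$\mathsf Z=\Gamma(O_{01},\mathcal G)\oplus\Gamma(O_{12},\mathcal G).$$

The Čech differential $\mathsf C=\bigoplus_j\Gamma(O_j,\mathcal G)\to\mathsf Z$ is injective by (3). Choose a $\mathbb T$-stable complement $H$ to its image, so that $H\cong H^1(X^\circ,\mathcal G)$.

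For $\gamma\in\mathsf C\otimes I$ and $\zeta\in H\otimes I$, act by the cochain $\exp\gamma$ on the cocycle $\exp\zeta$. This defines a power series $(\mathsf C\oplus H)\otimes I\to\mathsf Z\otimes I$ with invertible linear term. Hence every deformation is uniquely isomorphic to exactly one of the deformations $\mathcal E_\zeta$ defined by the cocycles $\exp\zeta$.

Write $(x,y)$ for the coordinates on $V_i$, ordered so that $x=x_i$. The same argument applies to $X_i\setminus o_i$ with its two standard charts. It shows that framed deformations of the trivial bundle there are given uniquely by the transition functions $\exp\eta$, where
$$\eta\in H_i\otimes I,\qquad H_i=x^{-1}y^{-1}\mathfrak g[x^{-1},y^{-1}].$$
Call these deformations $\mathcal E^i_\eta$. Note that
$$H_i=H^1(V_i\setminus o_i,\mathcal G)=H^2_{o_i}(\mathcal G).$$

*Step 2: comparison near the punctures.* The restriction of $\mathcal E_\zeta$ to
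$$V_i\setminus o_i=\{y\ne0\}\cup\{x\ne0\}$$
has transition function $g_{0i}$. We have a decomposition
$$\mathfrak g[x^{\pm1},y^{\pm1}]=\mathfrak g[x,y^{\pm1}]\ \oplus\ H_i\ \oplus\ x^{-1}\mathfrak g[x^{-1},y].$$
By the inverse function principle, there is a unique factorization
$$g_{0i}=\exp(\eta_i')\exp(\eta_i)\exp(\eta_i'')$$
with $\eta_i',\eta_i,\eta_i''$ in these three summands tensored with $I$. The outer factors are regular on the two respective charts. They define an isomorphism of deformations
$$\mathcal E_\zeta|_{V_i\setminus o_i}\cong\mathcal E^i_{\eta_i}|_{V_i\setminus o_i}. \tag{10}$$

By (4), the local cohomology sequence reads
$$0\to W_\lambda\to H\to H_1\oplus H_2\to0.$$
Choose an equivariant retraction $\rho:H\to W_\lambda$. Then $\zeta\mapsto(\rho\zeta,\eta_1,\eta_2)$ is a power series with invertible linear term. It is therefore a bijection
$$H\otimes I\ \to\ (W_\lambda\oplus H_1\oplus H_2)\otimes I. \tag{11}$$
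Both (10) and (11) are natural in $A$ and commute with $\mathbb T$.

*Step 3: filling in the punctures.* A *filling* of a deformation on $V_i\setminus o_i$ is an $A$-flat coherent extension to $V_i\times\operatorname{Spec}A$ whose reduction modulo $I$, under the given identification, is a subsheaf belonging to $Q_i(A/I)$. Lemma 5 shows that the bracket imposes no further condition at $o_i$.

By Zariski gluing and rigidity, an $A$-point of the completion of $\mathcal Y(\widehat{\mathbb P}^2,c)$ along $Q$ is the same as an element $\zeta$ together with fillings of $\mathcal E_\zeta$ at $o_1$ and $o_2$. Likewise, an $A$-point of the completion of $\mathcal Y(X_i,m_i)$ along $Q_i$ is an element $\eta_i$ together with a filling of $\mathcal E^i_{\eta_i}$.

The isomorphisms (10) identify the fillings, and (11) gives the required bijection. Corresponding families of sheaves are isomorphic on each $V_i$.

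*Step 4: the closures of the bundle loci.* For a family of framed sheaves over $S$, let $\Sigma\subset X\times S$ be the subscheme defined by its Fitting ideal of index $\dim\mathfrak g$. This is the non-locally-free locus, and it is finite over $S$. Let $\mathcal I\subset\mathcal O_S$ be the zeroth Fitting ideal of the direct image of $\mathcal O_\Sigma$.

The ideal $\mathcal I$ commutes with base change, and it vanishes exactly at the sheaves that are not vector bundles. By Step 3, our isomorphism carries $\mathcal I$ to the product $\mathcal I_1\mathcal I_2$ of the corresponding ideals of the two factors.

The schematic closure of the complement of $V(\mathcal I)$ is defined by the ideal of $\mathcal I$-power torsion. This ideal commutes with flat base change, and in particular with completion. The bundle loci are smooth, so their schematic closures are reduced, and they are the two varieties in the statement. This proves the first claim.

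*Step 5: resolutions.* Locally, the isomorphism has the form $\widehat R\cong\widehat R'$, where $R$ and $R'$ are coordinate rings of affine open subsets of the two varieties. By (D), both resolutions pull back to the functorial resolution of $\operatorname{Spec}\widehat R$. An isomorphism between two resolutions of a reduced scheme, over that scheme, is unique. So these identifications glue after completion and commute with every element of $\mathbb T$. ∎

## 5. The moduli space on the blowup

A $G$-bundle on $\mathbb P^1$ has a topological type in $\Lambda/\Lambda_0$, normalized so that $E_\lambda|_C$ has type $\lambda$. Define the type of $F\in\mathcal Y(\widehat{\mathbb P}^2,c)$ to be that of $F^{\vee\vee}|_C$.

Let $f$ be the strict transform of a line through $0$, so that $C+f\sim\ell$. If $f$ avoids the singularities of $F$, the type of $F$ is minus that of $F|_f$. Hence the type is locally constant.

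Fix $\kappa$ and $n$, and put $c=2h(n+\delta)$. Let $B$ be the type $\kappa$ part of $B(\widehat{\mathbb P}^2,c)$. Let $\widetilde Y\supset B$ be the functorial resolution of its closure. We keep the notation $\mathcal F$ and $\mathcal D$ for the pullbacks to $\widetilde Y$.

The coweight $\omega$ defines a grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. Put $\mathfrak u=\mathfrak g_{-1}$ and $\mathfrak p=\mathfrak g_{-1}\oplus\mathfrak g_0$, and let $P$ be the corresponding parabolic subgroup. By (1), $\dim G/P=2h\delta$. For $\kappa=0$ we have $P=G$.

**Proposition 9.** *The variety $\widetilde Y$ is irreducible, and $\varpi$ induces a projective equivariant surjection $\pi:\widetilde Y\to U_n$. Its general fibre is $G/P$, on which $\mathcal D$ restricts to $K_{G/P}^{-2}$.*

*Proof.* For $\widehat E\in B$, we have $H^2(\widehat E(-\ell-C))=0$ by (4). So restriction from $B$ to the stack of $G$-bundles on $C$ is smooth. The type $\kappa$ component of that stack is smooth and connected. In it, $E_\omega|_C$ is an open point, because $H^1(C,E_\omega|_C)=0$. Hence the locus $B^\circ$ where $\widehat E|_C\cong E_\omega|_C$ is open and dense in $B$.

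Put $R=\mathbb C[[x_1,x_2]]$. We have $H^1(C,E_\omega|_C\otimes\mathcal O(j))=0$ for $j\ge1$. So each $\widehat E\in B^\circ$ is isomorphic to $E_\omega$ on the formal neighbourhood of $C$, and hence over $\operatorname{Spec}R$ by Grothendieck's existence theorem. Now
$$E_\omega=\mathfrak u\otimes\mathcal O(C)+\mathfrak p\otimes\mathcal O+\mathfrak g\otimes\mathcal O(-C), \tag{12}$$
so over $R$ we have
$$p_*E_\omega=\mathfrak p\otimes R+\mathfrak g\otimes\mathfrak m,\qquad R^1p_*E_\omega=0.$$
Therefore $\varpi(\widehat E)=(E,2h\delta[0])$ for some $E\in\mathrm{Bun}^n$.

Fix $E\in\mathrm{Bun}^n$ and trivialize it over $R$. The points of $B^\circ$ above $E$ are exactly the extensions of $E|_{\mathbb P^2\setminus0}$ across $C$ of the form $gE_\omega$, with $g\in G(R)$. Distinct extensions give distinct points, by rigidity.

The sheaf (12) is preserved by $P(R)$ and by $\exp(\mathfrak g_1\otimes\mathfrak m)$. These groups generate $\{g:g(0)\in P\}$. The formula for $p_*E_\omega$ shows that no other $g$ preserves it. Thus varying $\mathfrak p$ in (12) gives a bijective morphism from $G/P$ to the fibre of $B^\circ\to\mathrm{Bun}^n$.

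The variety $B^\circ$ is smooth of pure dimension $2hn+2h\delta$, and all these fibres are irreducible of dimension $2h\delta$. So every component of $B^\circ$ dominates $\mathrm{Bun}^n$, and there is only one component.

It follows that $\varpi$ maps $\widetilde Y$ onto the copy $\varpi(Y_n)+2h\delta[0]$ of $\varpi(Y_n)$. This map lifts to the normalization $U_n$. A general fibre is smooth. By a dimension count, its intersection with $B^\circ$ is dense in it. That intersection is the image of $G/P$, hence closed. So the general fibre is $G/P$.

On $C\times G/P$, the family (12) has a filtration with graded pieces
$$\mathfrak u\otimes\mathcal O_C(-1),\qquad(\mathfrak p/\mathfrak u)\otimes\mathcal O_C,\qquad(\mathfrak g/\mathfrak p)\otimes\mathcal O_C(1),$$
where $\mathfrak u$ and $\mathfrak p$ now denote the tautological bundles. Therefore
$$\mathcal D|_{G/P}=\det(\mathfrak g/\mathfrak p)\otimes(\det\mathfrak u)^{-1}=K_{G/P}^{-2}.\qquad∎$$

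**Proposition 10.** *After replacing $\mathbb T$ by a finite cover, there is an equivariant line bundle $\mathcal L$ on $\widetilde Y$ with $\mathcal L^{2hk}\cong\mathcal D^k$ equivariantly, for some $k\ge1$. If $\kappa=0$, one can take $\mathcal L=\mathcal O(-\Theta)$ for an effective invariant divisor $\Theta$, supported where $F|_C$ is nontrivial.*

*Proof.* Let $f$ be the strict transform of the line $u=0$. Choose $u$ so that $f$ avoids the singularities of one chosen sheaf from each irreducible component of $\widetilde Y\setminus B$. Then $\mathcal F$ is locally free along $f$ over an open set $S\subset\widetilde Y$ whose complement has codimension at least $2$. Lemma 6 applies to $\mathcal F|_{f\times S}$. Denote its determinant bundle and canonical section by $\mathcal D_f$ and $\theta_f$.

Consider the exact sequence
$$0\to\mathcal O_C(-1)\to\mathcal O_{C+f}(-\ell)\to\mathcal O_f(-1)\to0 .$$
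Since $C+f$ is the curve $u=0$ in the pencil defining $J$, the bundle $\mathcal D\otimes\mathcal D_f$ is trivial on $S$. Moreover, up to a unit,
$$J(0)=\theta_C\,\theta_f, \tag{13}$$
where $\theta_C$ is the canonical invariant section of $\mathcal D^{-1}$.

Since $\operatorname{Pic}S=\operatorname{Pic}\widetilde Y$, Lemma 6(a) gives $\mathcal L$ non-equivariantly. Every line bundle on a smooth irreducible $\mathbb T$-variety can be linearized, uniquely up to a character. On a finite cover of $\mathbb T$, we can choose that character so that $\mathcal L^{2hk}\cong\mathcal D^k$ is equivariant.

Now let $\kappa=0$. The dense open set $B^\circ$ consists of the bundles $p^*E$. By (5), $J$ is the $2h$-th power of a monic polynomial whose coefficients are regular on $\widetilde Y$. Also $J(0)\not\equiv0$, because a suitable translate of any $E$ is trivial on the line $u=0$.

Thus $\operatorname{div}J(0)$ is divisible by $2h$. So is $\operatorname{div}\theta_f$, by Lemma 6(b). By (13), $\operatorname{div}\theta_C=2h\Theta$ for an effective divisor $\Theta$. Since $\theta_C$ is invariant, $\mathcal O(-2h\Theta)\cong\mathcal D$ equivariantly. ∎

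**Proposition 11.** *For every $d\in\mathbb Z$,*
$$\widehat Z_{\kappa,d,n}=\chi(\widetilde Y,\mathcal L^{-d})=(t_1t_2)^{-h(n+\delta)}\,\chi(\widetilde Y,K_{\widetilde Y}\otimes\mathcal L^{h-d}). \tag{14}$$

*Proof.* The fixed locus of $\widetilde Y$ lies over the vertex of $M_0(c)$, so it is projective.

Let $F$ be the sheaf at a fixed point. Then $T$ acts on the principal bundle of $F^{\vee\vee}$, extending its action on the framing. Homomorphisms $T\to G$ are rigid up to conjugacy, and $T$ is its own centralizer. So this action defines a reduction to $T$ compatible with the framing.

A line bundle that is trivial on $\ell$ is a power of $\mathcal O(C)$. Hence $F^{\vee\vee}=E_\lambda$ for a unique $\lambda\in\kappa$. The quotient $F^{\vee\vee}/F$ is supported at the fixed points $o_1,o_2$. Thus $F$ lies in exactly one of the sets $Q$ of §4. By Theorem 8 and (C), the lengths are $m_i=2hn_i$. The fixed locus is therefore a disjoint union of closed pieces indexed by $\xi\in\Xi_{\kappa,n}$.

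We next compute $\mathcal D|_Q$. For every $j\in\mathbb Z$,
$$\chi\big(\mathcal O(-jC)\otimes\mathcal O_C(C)\big)=\frac{t_1^j-t_2^j}{t_1-t_2}.$$
This virtual representation has rank $j$ and determinant $(t_1t_2)^{j(j-1)/2}$. By (1), the bundle $E_\lambda$ contributes $a^{2h\lambda}(t_1t_2)^{h(\lambda,\lambda)}$ to $\mathcal D$.

On $V_i$ we have $[\mathcal O_C(C)]=(t_i^{-1}-1)[\mathcal O]$. So removing the universal quotient of length $m_i$ multiplies the determinant by $t_i^{m_i}$. Hence
$$\mathcal D|_Q\cong w_\xi^{2h}\,\mathcal O_Q.$$
On the piece indexed by $\xi$, the bundle $\mathcal L$ is therefore $w_\xi$ times a torsion line bundle with trivial action. By Hirzebruch–Riemann–Roch, the torsion factor does not affect the localization formula.

Let $Y'$ be the functorial resolution of $W_\lambda\times Y_{n_1}\times Y_{n_2}$, with the actions (9). All its fixed points lie over $0\times Q_1\times Q_2$. Theorem 8 identifies its fixed locus with the piece indexed by $\xi$, together with the normal bundles. So this piece contributes $w_\xi^m\chi(Y',\mathcal O)$ to $\chi(\widetilde Y,\mathcal L^m)$, and $w_\xi^m\chi(Y',K_{Y'})$ to $\chi(\widetilde Y,K_{\widetilde Y}\otimes\mathcal L^m)$.

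The variety $Y'$ is also a resolution of $W_\lambda\times U_{n_1}\times U_{n_2}$. By Proposition 7 this product has rational Gorenstein singularities. So the derived direct images of $\mathcal O_{Y'}$ and $K_{Y'}$ are its structure sheaf and its canonical bundle. Using (8), (9) and Proposition 7, we obtain
$$\chi(Y',\mathcal O)=Z_\xi,$$
$$\chi(Y',K_{Y'})=a^{-h\lambda}t_2^{hn_1}t_1^{hn_2}Z_\xi=(t_1t_2)^{h(n+\delta)}w_\xi^{-h}Z_\xi .$$
Summing over $\xi$ proves (14). ∎

## 6. Proof of Theorem 1

Write $K=K_{\widetilde Y}$.

**The case $d=0$.** By Propositions 7 and 9 and (F2), $R\pi_*\mathcal O_{\widetilde Y}=\mathcal O_{U_n}$. So (14) gives $\widehat Z_{\kappa,0,n}=Z_n$.

**The case $d=h$.** We have $\dim\widetilde Y=2hn+2h\delta$. By (2), the previous case and (6),
$$\chi(\widetilde Y,K)=(-1)^{2h\delta}\,\overline{Z_n}=(-1)^{2h\delta}(t_1t_2)^{hn}Z_n .$$
So (14) gives $\widehat Z_{\kappa,h,n}=(-1)^{2h\delta}(t_1t_2)^{-h\delta}Z_n$.

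**Vanishing of higher cohomology.** By (B), $\mathcal L$ is $\pi$-nef. By Proposition 9, $\mathcal L^h$ is numerically equivalent to $K_{G/P}^{-1}$ on the general fibre, so $\mathcal L$ is $\pi$-big. Since $U_n$ is affine, (F1) and (14) give
$$(t_1t_2)^{h(n+\delta)}\,\widehat Z_{\kappa,d,n}=\operatorname{ch}H^0(\widetilde Y,K\otimes\mathcal L^{h-d})\qquad(d<h). \tag{15}$$
If $\kappa=0$, then $\pi$ is birational, and (15) also holds for $d=h$.

**The case $\kappa\ne0$, $0<d<h$.** The general fibre $G/P$ has positive dimension. On it, $K\otimes\mathcal L^{h-d}$ is numerically equivalent to $\mathcal L^{-d}$, which is anti-ample. So it has no sections there. The torsion-free sheaf $\pi_*(K\otimes\mathcal L^{h-d})$ has rank zero, and therefore vanishes. By (15), $\widehat Z_{\kappa,d,n}=0$.

**The case $\kappa=0$, $0<d<h$.** Since $\mathcal L=\mathcal O(-\Theta)$, there are equivariant inclusions
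$$H^0(K\otimes\mathcal L^{h})\subset H^0(K\otimes\mathcal L^{h-1})\subset\dots\subset H^0(K).$$
These are finitely generated $\mathbb C[U_n]$-modules, so their weight spaces are finite-dimensional. By (15) and the cases $d=0$ and $d=h$, both ends have character $(t_1t_2)^{hn}Z_n$. Hence all the inclusions are equalities, and (15) gives $\widehat Z_{0,d,n}=Z_n$. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Since $h\ge2$, Theorem 1 gives $Z_n=\sum_\xi w_\xi^{-d}Z_\xi$ for $d=0,1,2$. Combine these three equations with the coefficients
$$1,\qquad-(t_1^n+t_2^n),\qquad(t_1t_2)^n. \tag{16}$$
The left side becomes $(1-t_1^n)(1-t_2^n)Z_n$. The term $Z_\xi$ acquires the factor $(1-t_1^n/w_\xi)(1-t_2^n/w_\xi)$. This factor vanishes if $n_1=n$ or $n_2=n$. ∎

*Proof of Corollary 3.* Let $\mathcal R$ be the local ring of $\mathbb T$ at the given point. Each $L_\lambda$ is a unit in $\mathcal R$. Write $\log Z=\sum_m\phi_mq^m$. The action of $GL_2$ on the plane shows that $\phi_m$ is symmetric in $t_1,t_2$.

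Assume inductively that $(1-t_1)(1-t_2)\phi_m\in\mathcal R$ for $m<n$. For such $m$ and any $\lambda\in\Lambda_0$,
$$t_1^{-dm}\phi_m(t_1,t_2/t_1,at_1^\lambda)-\phi_m(t_1,t_2/t_1,a)=\frac{g(t_1,t_2,a)}{t_1-t_2}$$
with $g\in\mathcal R$, because the poles along $t_1=1$ cancel. The corresponding difference for the second chart is $g(t_2,t_1,a)/(t_2-t_1)$. The sum of the two lies in $\mathcal R$.

Divide the identity $Z=\sum_m\widehat Z_{0,d,m}q^m$ by $Z(t_1,t_2/t_1,a;q)\,Z(t_1/t_2,t_2,a;q)$. Take logarithms and compare coefficients of $q^n$. The $\phi_m$ with $m<n$ enter only through the sums just considered. Hence, for $d=0,1,2$,
$$\phi_n\equiv t_1^{-dn}\phi_n(t_1,t_2/t_1,a)+t_2^{-dn}\phi_n(t_1/t_2,t_2,a)\pmod{\mathcal R}.$$
The combination (16) gives $(1-t_1^n)(1-t_2^n)\phi_n\in\mathcal R$. Since $(1-t_i^n)/(1-t_i)$ is a unit, this completes the induction. ∎

*Proof of Corollary 4.* The case $j=0$ is the limit of $\widehat Z_{0,0,n}=Z_n$. Let $j\geq1$ and take $\kappa=0$ in §5.

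Suppose that the cycle of $\varpi(F)$ does not contain $0$. Then $p_*F$ is locally free near $0$. The map $p^*p_*F\to F$ is an isomorphism off $C$, and both sheaves have $c_1=0$. So it is an isomorphism in codimension one, and hence near $C$. Thus $F|_C$ is trivial.

It follows that $\varpi(\Theta)$ lies in the part of (7) where the cycle contains $0$. This part has dimension at most $2hn-2h$.

The class $(1-\mathcal L)^j$ is supported on $\Theta$. The character of an equivariant coherent sheaf on $U_n$ whose support has dimension at most $s$ is $O(\beta^{-s})$. Hence (14) gives
$$\sum_{\xi\in\Xi_{0,n}}(1-w_\xi)^jZ_\xi=O(\beta^{2h-2hn}).$$
The left side equals $\beta^{j-2hn}\big(\sum_\xi\mu_\xi^{\,j}z_\xi+O(\beta)\big)$. So $\sum_\xi\mu_\xi^{\,j}z_\xi=0$ for $0<j<2h$. ∎
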